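\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{constr}[equation]{Construction}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ef}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}

\begin{document}
\title[Multiplication maps of general vector bundles]%
{Multiplication maps of general vector bundles on curves}
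\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the multiplication map
$H^0(\Ef)\otimes H^0(\Ff)\to H^0(\Ef\otimes\Ff)$ has maximal rank when $\Ef$ and $\Ff$ are
general stable bundles, of any ranks and degrees, on a general curve of genus $g\geq 3$.
In genus two there are exceptions, and we determine all of them.
The proof is by degeneration to reducible scrolls.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

Many questions on the projective geometry of a curve $C$ of genus $g$, and of the scrolls over it,
come down to finding the rank of the multiplication map
\[
\tau_{\Ef,\Ff}\colon H^0(C,\Ef)\otimes H^0(C,\Ff)\longrightarrow H^0(C,\Ef\otimes\Ff)
\]
of two vector bundles. By a theorem of Butler \cite{Bu1}, which extends one of Mumford \cite{Mu} on
line bundles, this map is surjective if $\Ef$ and $\Ff$ are semistable, with slopes
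$\mu(\Ef)\geq 2g$ and $\mu(\Ff)>2g$. A lower bound for its rank is due to Re \cite{Re}. Its
injectivity for general non-special stable bundles was studied by Ballico \cite{Ba}
(cf.\ also \cite{GT}, where one of the factors is the canonical bundle). In view of the maximal rank
theorem for curves in projective space (cf.\ \cite{BE}, \cite{La}), one asks whether
$\tau_{\Ef,\Ff}$ is always injective or surjective when $C$, $\Ef$ and $\Ff$ are general.

In this paper we answer this question for all ranks, all degrees and all $g\geq2$. Put
$\alpha=\mu(\Ef)-g$ and $\beta=\mu(\Ff)-g$. The map is easily seen to be injective unless both numbers
are positive. If they are, Theorem \ref{thm:main} and Proposition \ref{prop:g2} say that, for general $C$,
$\Ef$ and $\Ff$:
\begin{enumerate}[(i)]
\item if $g\geq 3$, then $\tau_{\Ef,\Ff}$ is injective for $\alpha\beta\leq g$ and surjective for
$\alpha\beta\geq g$;
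\item if $g=2$, the same holds except when $\alpha>1$, $\beta>1$ and $\alpha+\beta<3$, in which case
$\tau_{\Ef,\Ff}$ is neither injective nor surjective.
\end{enumerate}
For instance, for two general bundles of the same slope $\mu>g\geq3$, Butler's condition $\mu>2g$ is
replaced by the necessary and sufficient condition $\mu\geq g+\sqrt g$.

In \S\,\ref{S:Not} we set up notation and recall Hirschowitz's theorem on the tensor product of two
general bundles. In \S\,\ref{S:Pre} we use that theorem to settle the cases $\min\{\alpha,\beta\}\leq1$ and $g=2$.

In \S\,\ref{S:Red} we specialize to a rational or elliptic curve with rational bridges attached
(cf.\ Construction \ref{const:X}). For one bundle of rank two and a rational base, this is the degeneration of
a scroll to the union of a rational normal scroll and $g$ quadrics, due to Calabri, Ciliberto, Flamini and
Miranda \cite[\S\,5]{CCFM}. Letting the gluing matrices degenerate as well, we break the problem into
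interpolation problems on the square of the base curve, which are solved in \S\,\ref{S:Int}.

The main theorem is proved in \S\,\ref{S:Main}. The difficulty comes from non-integral slopes.
Direct sums of line bundles force one to round $\alpha$ and $\beta$, and near the hyperbola $\alpha\beta=g$
some pairs of summands then have a kernel while others have a cokernel. We choose the gluing matrices so
as to move exactly the right number of conditions from one pair of summands to another.

Finally, in \S\,\ref{S:App} we deduce that, for $g\geq3$, the kernel bundle $M_\Ef$ of a general bundle has a theta
divisor in every rank in which this is numerically possible (cf.\ Corollary \ref{cor:theta}). This is a strong
form of the semistability predicted by Butler \cite{Bu2}. We refer to \cite{FL} for kernel bundles of line
bundles, and to \cite{FNO} for the stability of $M_\Ef$ when $g\geq8$ and $\mu(\Ef)>2g-2$.

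\section{Notation and preliminaries}\label{S:Not}

We work over $\C$. For a real number $x$ we write $\{x\}=x-\fl{x}$. A linear map has \emph{maximal rank}
if it is injective or surjective. A vector bundle on a curve is \emph{non-special} if its $H^1$ vanishes.

Let $C$ be a connected, projective, at most nodal curve of arithmetic genus $g\geq2$, and let $\Ef$, $\Ff$
be vector bundles on $C$ of ranks $r$, $s$. Throughout the paper we set
\[
\alpha=\frac{\deg\Ef}{r}-g,\qquad \beta=\frac{\deg\Ff}{s}-g,\qquad m=r\alpha\in\ZZ .
\]
By Riemann--Roch, $\chi(\Ef)=r(\alpha+1)$, $\chi(\Ff)=s(\beta+1)$ and
\begin{equation}\label{eq:index}
\chi(\Ef)\chi(\Ff)-\chi(\Ef\otimes\Ff)=rs(\alpha\beta-g).
\end{equation}

On a smooth curve of genus $g\geq 2$, the stack of vector bundles of given rank and degree is smooth and
irreducible, and stable bundles are dense in it (see e.g.\ the appendix of \cite{Ho}). The stack of
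triples $(C,\Ef,\Ff)$, with $C$ smooth and with given genus, ranks and degrees, is smooth over
$\mathcal M_g$, so it is irreducible too. The word \emph{general} refers to dense open subsets of these stacks.

\begin{theorem}[{Hirschowitz \cite{Hi}, cf.\ \cite[Theorem 1.2]{RT}}]\label{thm:Hi}
Let $(\mathcal G,\mathcal G')$ be a general pair of vector bundles, of any given ranks and degrees, on a
smooth curve of genus $g\geq2$. Then $h^0(\mathcal G\otimes\mathcal G')=0$ or
$h^1(\mathcal G\otimes\mathcal G')=0$.
\end{theorem}

In particular, a general bundle has $h^0=0$ or $h^1=0$. Moreover, if $\alpha,\beta>0$ and $(\Ef,\Ff)$ is general, then
$\Ef$, $\Ff$ and $\Ef\otimes\Ff$ are non-special. By \eqref{eq:index}, maximal rank of $\tau_{\Ef,\Ff}$ then means
injectivity for $\alpha\beta\leq g$ and surjectivity for $\alpha\beta\geq g$.

If $\Ef$ is globally generated, its \emph{kernel bundle} $M_\Ef$ is defined by
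\[
0\to M_\Ef\to H^0(\Ef)\otimes\Oc_C\to\Ef\to0 .
\]
The kernel of $\tau_{\Ef,\Ff}$ is $H^0(M_\Ef\otimes\Ff)$. Its cokernel injects into $H^1(M_\Ef\otimes\Ff)$, and
equals it if $\Ff$ is non-special.

\begin{lemma}\label{lem:smooth}
Let $\Ef$, $\Ff$ be vector bundles on a connected nodal curve $X$ of arithmetic genus $g\geq2$. Assume that
$\Ef$, $\Ff$ and $\Ef\otimes\Ff$ are non-special and that $\tau_{\Ef,\Ff}$ has maximal rank. Then the
multiplication map of the general triple with the same genus, ranks and degrees has maximal rank.
\end{lemma}

\begin{proof}
The curve $X$ can be smoothed, and the two bundles extend to the smoothing because $H^2$ vanishes on a curve.
By non-speciality, the three spaces of sections form vector bundles on the base of the family, and maximal
rank is an open condition. We conclude by the irreducibility of the stack of triples.
\end{proof}

\section{Preliminary results on multiplication maps}\label{S:Pre}

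In this section $C$ is any smooth curve of genus $g\geq2$, with canonical bundle $K$.

\begin{lemma}\label{lem:gg}
If $\alpha>0$, a general $\Ef$ is globally generated, and $\Ef$ and $\det\Ef$ are non-special.
\end{lemma}

\begin{proof}
It suffices to find one such bundle. Let $d=m+rg$. Take general points $p_1,\dots,p_d\in C$ and general
vectors $v_1,\dots,v_d\in\C^r$. Let $\Ef\supset\Oc_C^{\oplus r}$ be the sheaf of vector-valued functions
having at most a simple pole at each $p_k$, with polar part proportional to $v_k$. The coboundary
\[
\C^d=H^0(\Ef/\Oc_C^{\oplus r})\longrightarrow H^1(\Oc_C^{\oplus r})=H^0(K^{\oplus r})^\vee
\]
sends the $k$-th basis vector to the functional $\omega\mapsto\langle\omega(p_k),v_k\rangle$. The functionals
of this form make up an irreducible cone which spans the target, so any $rg$ of our $d$ functionals are a
basis. Hence $h^1(\Ef)=0$. Since $d>rg$, for each $k$ there is a section of $\Ef$ with a pole at $p_k$, so
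$\Ef$ is globally generated. Finally, $\det\Ef=\Oc_C(\sum p_k)$ is general of degree $d>g$.
\end{proof}

\begin{proposition}\label{prop:small}
Let $(\Ef,\Ff)$ be general. If $\min\{\alpha,\beta\}\leq0$, then $\tau_{\Ef,\Ff}$ is injective. If
$\min\{\alpha,\beta\}\leq1$, it has maximal rank.
\end{proposition}

\begin{proof}
We may assume $\alpha\leq\beta$. If $\alpha\leq0$ and $p\in C$ is a fixed point, then $\Ef(-p)$ is general with
$\chi\leq0$, so it has no sections. Thus $H^0(\Ef)\otimes\Oc_C\to\Ef$ is injective, and so is $\tau_{\Ef,\Ff}$.

Let $0<\alpha\leq1$, i.e.\ $1\leq m\leq r$. Let $Q$ be the open subset of the Quot scheme parametrizing exact
sequences of vector bundles
\[
0\to\N^\vee\to\Oc_C^{\oplus(r+m)}\to\Ef\to0,
\]
where $\Ef$ has rank $r$ and degree $m+rg$, and $h^1(\Ef)=h^1(\N)=h^0(\N^\vee)=0$. For such a sequence,
$\N^\vee\cong M_\Ef$. To see that $Q\neq\emptyset$, write $r=r_1+\dots+r_m$ with all $r_k\geq1$ and take
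$\Ef=\bigoplus\Ef_k$, with $\Ef_k$ general of rank $r_k$ and degree $r_kg+1$. Then
$M_\Ef=\bigoplus(\det\Ef_k)^{-1}$, and the conditions hold by Lemma \ref{lem:gg}.

Now $Q$ is open in the vector bundle with fibre $H^0(\Ef)^{\oplus(r+m)}$ over the stack of non-special bundles
$\Ef$. Hence it is irreducible and dominates this stack. Dualizing the sequence, we see in the same way that
it dominates the stack of the bundles $\N$. So the pair $(M_\Ef,\Ff)$ is general if $(\Ef,\Ff)$ is, and
Theorem \ref{thm:Hi} applies.
\end{proof}

\begin{proposition}\label{prop:g2}
Let $g=2$ and let $(\Ef,\Ff)$ be general. Then $\tau_{\Ef,\Ff}$ has maximal rank unless
\[
\alpha>1,\qquad\beta>1,\qquad\alpha+\beta<3 .
\]
In that case its kernel has dimension $rs(\alpha-1)(\beta-1)$ and its cokernel has dimension $rs(3-\alpha-\beta)$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:small} we may assume $\alpha,\beta>1$, so that $\Ef\otimes K^{-1}$ and
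$\Ff\otimes K^{-1}$ are non-special. Let $\pi\colon C\to\Pp^1$ be the canonical map and $\iota$ the
hyperelliptic involution. The bundle $\pi_*\Ef$ has rank $2r$, degree $m-r$ and $h^1((\pi_*\Ef)(-1))=0$.
Hence it is globally generated, with kernel bundle $\Oc_{\Pp^1}(-1)^{\oplus(m-r)}$. The kernel of the surjection
$\pi^*\pi_*\Ef\to\Ef$ is $\iota^*\Ef\otimes K^{-3}$, since the ramification divisor of $\pi$ belongs to $|3K|$.
We obtain an exact sequence
\begin{equation}\label{eq:g2}
0\to(K^{-1})^{\oplus(m-r)}\to M_\Ef\to\iota^*\Ef\otimes K^{-3}\to0 .
\end{equation}
Tensor it with $\Ff$. The first term becomes non-special, with $rs(\alpha-1)(\beta-1)$ independent sections. The last
one has $\chi=rs(\alpha+\beta-3)$, and it has $h^0=0$ or $h^1=0$ by Theorem \ref{thm:Hi}. The assertion follows.
\end{proof}

\section{Reducible scrolls}\label{S:Red}

In this section $\alpha,\beta>1$. For $i\in\ZZ/r$ and $j\in\ZZ/s$ we put
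\begin{align*}
\alpha_i&=\ce{i\alpha}-\ce{(i-1)\alpha}, & x_i&=\ce{i\alpha}-i\alpha,\\
\beta_j&=\ce{j\beta}-\ce{(j-1)\beta}, & y_j&=\ce{j\beta}-j\beta .
\end{align*}
These are well defined, since $r\alpha$ and $s\beta$ are integers. We have
$\alpha_i\in\{\fl\alpha,\ce\alpha\}$ and $\sum\alpha_i=r\alpha$, and likewise for the $\beta_j$. Moreover
$x_i,y_j\in[0,1)$ and
\begin{equation}\label{eq:xy}
x_i-x_{i-1}=\alpha_i-\alpha,\qquad y_j-y_{j-1}=\beta_j-\beta .
\end{equation}
(Balanced sequences of this kind, with cyclic gluings, also occur in the description of simple bundles on a nodal
cubic, cf.\ \cite{BDG}.)

\begin{constr}\label{const:X}
Let $B$ be a smooth curve of genus $g_0\in\{0,1\}$. We allow $g_0=1$ only if $\alpha,\beta\geq2$. Let
$h=g-g_0$, and let $p_k,q_k$, $1\leq k\leq h$, be general points of $B$. Let
\[
X=B\cup R_1\cup\dots\cup R_h,
\]
where $R_k\cong\Pp^1$ is attached by identifying $(1:0)$ with $p_k$ and $(0:1)$ with $q_k$. This is a nodal curve
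of arithmetic genus $g$. Take general line bundles $L_i$, $M_j$ on $B$, of degrees $\alpha_i+g_0$ and
$\beta_j+g_0$. Let $\Ef$, $\Ff$ be vector bundles on $X$ with
\[
\Ef|_B=\bigoplus_iL_i,\quad \Ff|_B=\bigoplus_jM_j,\quad
\Ef|_{R_k}=\Oc(1)^{\oplus r},\quad \Ff|_{R_k}=\Oc(1)^{\oplus s}.
\]
Let $(u:v)$ be the coordinates of $R_k$, and trivialize $\Oc(1)$ by $u$ at $p_k$ and by $v$ at $q_k$. The gluings
then amount to isomorphisms
\[
\varphi_k\colon\Ef_{q_k}\to\Ef_{p_k},\qquad\psi_k\colon\Ff_{q_k}\to\Ff_{p_k},
\]
which can be chosen arbitrarily. The bundles $\Ef$ and $\Ff$ have slopes $\alpha+g$ and $\beta+g$.
\end{constr}

The bundles $\Ef$, $\Ff$ and $\Ef\otimes\Ff$ are non-special. Indeed, so are their restrictions to $B$, as well as
their restrictions to the $R_k$ twisted by $-p_k-q_k$.

Let $\Delta\subset B\times B$ be the diagonal, and set
\[
z_k=(p_k,q_k),\qquad z_k'=(q_k,p_k),\qquad V_{ij}=H^0\big((L_i\boxtimes M_j)(-\Delta)\big).
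\]
The space $V_{ij}$ is the kernel of $\tau_{L_i,M_j}$. This map is surjective (by \cite{Mu} if $g_0=1$, as both degrees are
at least $3$), so
\begin{equation}\label{eq:dimV}
\dim V_{ij}=\alpha_i\beta_j-g_0 .
\end{equation}

\begin{lemma}\label{lem:Phi}
In the setting of Construction \ref{const:X}, $\tau_{\Ef,\Ff}$ has maximal rank if and only if the map
\begin{gather*}
\Phi\colon\bigoplus_{i,j}V_{ij}\longrightarrow\bigoplus_{k=1}^h\Ef_{p_k}\otimes\Ff_{q_k},\\
\Phi(T)_k=T(z_k)+(\varphi_k\otimes\psi_k^{-1})\,T(z_k'),
\end{gather*}
has maximal rank.
\end{lemma}

\begin{proof}
A section $e$ of $\Ef|_B$ extends uniquely to $X$, by $e(p_k)u+\varphi_k(e(q_k))v$ on $R_k$, and similarly
for $\Ff$. So we may regard $T\in H^0(\Ef)\otimes H^0(\Ff)$ as a section of $\Ef|_B\boxtimes\Ff|_B$. Its image
under $\tau_{\Ef,\Ff}$ vanishes on $B$ if and only if $T\in\bigoplus V_{ij}$. In that case the coefficients of
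$u^2$ and $v^2$ on $R_k$ vanish too, and the coefficient of $uv$ is
\[
(1\otimes\psi_k)\,T(z_k)+(\varphi_k\otimes1)\,T(z_k').
\]
Hence $\ker\tau_{\Ef,\Ff}=\ker\Phi$. By \eqref{eq:index} and \eqref{eq:dimV}, for both maps the dimension of the source
minus that of the target is $rs(\alpha\beta-g)$.
\end{proof}

We now let the gluings degenerate. The following data record how this is done.

\begin{definition}\label{def:array}
An \emph{array} is a pair of $r\times h$ matrices $(\theta_{ik})$, $(\theta'_{ik})$, with rational entries in
$[0,1]$, such that each column of the second is a permutation of the corresponding column of the first. To an array we
attach the sets
\[
Z_{ij}=\{z_k:\theta_{ik}+y_j\geq1\}\cup\{z_k':\theta'_{ik}+y_{j-1}<1\}
\]
and the maps $\mathrm{ev}_{ij}\colon V_{ij}\to\C^{Z_{ij}}$ given by evaluation at their points.
\end{definition}

\begin{proposition}\label{prop:array}
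Assume that, for some array, the maps $\mathrm{ev}_{ij}$ are all injective or all surjective. Then the
multiplication map of the general triple has maximal rank.
\end{proposition}

\begin{proof}
Trivialize the $L_i$ and the $M_j$ at the points $p_k$, $q_k$. Let $\sigma_k$ be a permutation with
$\theta'_{\sigma_k(i),k}=\theta_{ik}$, and let $N$ be a common denominator of the $\theta_{ik}$ and the $y_j$.
The integer
\[
w_{ijk}=2N(\theta_{ik}+y_j-1)+1
\]
is positive if $\theta_{ik}+y_j\geq1$, and negative otherwise. For fixed $k$, it is the sum of an integer
depending only on $i$ and one depending only on $j$. Therefore, for each $t\in\C^*$, we can choose monomial
matrices $\varphi_k$, $\psi_k$ such that the components of $\Phi$ are
\[
\Phi(T)_{ijk}=T_{ij}(z_k)+t^{w_{ijk}}\,T_{\sigma_k(i),j+1}(z_k').
\]
Multiply each component with $w_{ijk}<0$ by $t^{-w_{ijk}}$. This does not change the rank, and the resulting map
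has a limit for $t\to0$. The $(i,j,k)$-component of the limit is $T_{ij}(z_k)$ if $\theta_{ik}+y_j\geq1$, and
$T_{\sigma_k(i),j+1}(z_k')$ otherwise. Up to the order of the components, the limit is thus
$\bigoplus\mathrm{ev}_{ij}$. Hence $\Phi$ has maximal rank for general $t$, and we apply Lemmas \ref{lem:Phi}
and \ref{lem:smooth}.
\end{proof}

In order to count the points of $Z_{ij}$, for real numbers $\theta$, $\theta'$ we set
\[
\delta_j(\theta,\theta')=\fl{\theta+y_j}-\fl{\theta'+y_{j-1}} .
\]
Then $Z_{ij}$ contains exactly $1+\delta_j(\theta_{ik},\theta'_{ik})$ of the two points $z_k$, $z_k'$, so
\begin{equation}\label{eq:count}
|Z_{ij}|=h+\sum_{k=1}^h\delta_j(\theta_{ik},\theta'_{ik}).
\end{equation}
All our counts rest on the following consequence of \eqref{eq:xy}:
\begin{equation}\label{eq:key}
\delta_j(\theta,\theta-\beta)=\beta_j\qquad\text{for every real }\theta .
\end{equation}

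\section{Interpolation of symmetric pairs of points}\label{S:Int}

The sets $Z_{ij}$ are not general, because they may contain both $z_k$ and $z_k'$. We call a subset of $B\times B$ of the form
$\{(p,q),(q,p)\}$, with $p\neq q$, a \emph{symmetric pair}. In this section $Z$ denotes the union of $\nu(Z)$ general
symmetric pairs and of some further general points, and we put
\[
\lambda(Z)=|Z|-\nu(Z).
\]
Thus $\nu(Z_{ij})$ is the number of indices $k$ with $\delta_j(\theta_{ik},\theta'_{ik})=1$, and $\lambda(Z_{ij})$ is
the number of those with $\delta_j(\theta_{ik},\theta'_{ik})\geq0$.

\begin{remark}\label{rem:pairs}
Let $V$ be a $d$-dimensional space of sections of a line bundle on $B\times B$. If $\fl{d/2}$ general symmetric
pairs impose independent conditions on $V$, then $V\to\C^Z$ has maximal rank for every $Z$ as above. Indeed, by
adding general points to $Z$, or removing points from it, we may assume $|Z|=d$. Then $Z$ specializes to
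$\fl{d/2}$ general symmetric pairs, together with one general point if $d$ is odd.
\end{remark}

The next two lemmas are proved by placing points on curves, as in the \emph{m\'ethode d'Horace} \cite{Hi2}.

\begin{lemma}\label{lem:rat}
Let $B=\Pp^1$, let $a,b\geq1$ and let $V=H^0(\Oc_{\Pp^1\times\Pp^1}(a-1,b-1))$. Then $V\to\C^Z$ has maximal rank in each of
the following cases:
\begin{enumerate}[(i)]
\item $a\neq b$;
\item $a=b$ and $\nu(Z)\leq\binom a2$;
\item $a=b$ and $\lambda(Z)\geq\binom{a+1}2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We regard $V$ as the space of polynomials $f(x,y)$ of degree less than $a$ in $x$ and less than $b$ in $y$.

(i) By symmetry we may assume $a<b$. By Remark \ref{rem:pairs}, it suffices to show that $\fl{ab/2}$ general
symmetric pairs impose independent conditions. We use induction on $a$, the cases $a=0$ (where $V=0$) and $a=1$ being clear.
Let $a\geq2$ and $n=a+b-2$. Specialize $n$ of the pairs to $\{(c_k,2c_k),(2c_k,c_k)\}$, with $c_1,\dots,c_n\in\C^*$
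general. If $f$ vanishes on them and $c$ is its coefficient of $x^{a-1}y^{b-1}$, then
\[
f(x,2x)=2^{b-1}c\prod_k(x-c_k),\qquad f(2x,x)=2^{a-1}c\prod_k(x-c_k).
\]
Setting $x=0$ and using $a\neq b$, we get $c=0$. Hence $f=(y-2x)(x-2y)f'$, where $f'$ has degree less than $a-2$ in
$x$ and less than $b-2$ in $y$. Since $ab-2n=(a-2)(b-2)$, the inductive hypothesis applies to $f'$ and the remaining pairs.

(ii) As before, we may assume $|Z|=a^2$. Then $Z$ specializes to a grid $S\times S$ with $|S|=a$, which consists of
$\binom a2$ symmetric pairs and $a$ further points. No non-zero $f\in V$ vanishes on the grid.

(iii) If $|Z|\leq a^2$, then $\nu(Z)=|Z|-\lambda(Z)\leq\binom a2$ and (ii) applies. If $|Z|>a^2$, remove points one at
a time from the symmetric pairs of $Z$, which does not change $\lambda$. We stop when $a^2$ points are left or no
pair is left. By (ii), no non-zero $f\in V$ vanishes on the remaining set.
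\end{proof}

\begin{lemma}\label{lem:ell}
Let $B$ be an elliptic curve and let $a,b\in\{2,3\}$. Let $L$, $M$ be general line bundles of degrees $a+1$, $b+1$
and let $\Lc=(L\boxtimes M)(-\Delta)$. Then $H^0(\Lc)\to\C^Z$ has maximal rank for every $Z$.
\end{lemma}

\begin{proof}
We have $h^0(\Lc)=ab-1$. We may assume $a\leq b$, and we use Remark \ref{rem:pairs}. Let $F_1$, $F_2$ be fibres of the
two projections of $B\times B$, and fix two distinct fibres $\Gamma$, $\Gamma'$ of the sum map $B\times B\to B$. These two curves
are invariant under the exchange of the factors, and $\Delta+\Gamma\equiv2F_1+2F_2$, where $\equiv$ denotes numerical
equivalence. We have $\Lc\cdot\Gamma=a+b-2$. If we fix $a+b-2$ points on $\Gamma$ and then take $L$ general, every section of
$\Lc$ vanishing at these points vanishes on $\Gamma$. The same holds for $\Gamma'$.

If $a=b=2$, put one symmetric pair on $\Gamma$. Since $\Lc(-\Gamma)\equiv F_1+F_2$ has $h^0=1$, the pair imposes two
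conditions.

If $a=2$ and $b=3$, put one symmetric pair and one further point on $\Gamma$. Since $\Lc(-\Gamma)\equiv F_1+2F_2$, this bundle
is of the form $L'\boxtimes M'$, with $\deg L'=1$ and $\deg M'=2$. None of its non-zero sections vanishes on a general
symmetric pair. So the five points impose independent conditions.

If $a=b=3$, put two symmetric pairs on each of $\Gamma$ and $\Gamma'$. We have
$\Lc(-\Gamma-\Gamma')\equiv\Delta$, so the divisor of a non-zero section of this bundle would be a fibre of the difference
map $B\times B\to B$. The restriction of the bundle to $\Delta$ would then be trivial, which is false for general $L$. So the eight points impose
independent conditions.
\end{proof}

\section{The maximal rank theorem}\label{S:Main}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Let $C$ be a general curve of genus $g\geq3$, and let $(\Ef,\Ff)$ be a general pair of stable vector bundles on $C$, of any
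given ranks and degrees. Then $\tau_{\Ef,\Ff}$ has maximal rank. More precisely, it is injective if
$\min\{\alpha,\beta\}\leq0$ or $\alpha\beta\leq g$, and it is surjective if $\alpha,\beta>0$ and $\alpha\beta\geq g$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:small} and by symmetry, we may assume $\alpha\geq\beta>1$. We have to find an array as in
Proposition \ref{prop:array}.

If $g\leq\fl\alpha\fl\beta$, take $B=\Pp^1$ and the zero array. Each $Z_{ij}$ consists of $g\leq\alpha_i\beta_j$ general
points, so all the $\mathrm{ev}_{ij}$ are surjective. From now on we assume
\begin{equation}\label{eq:range}
\fl\alpha\fl\beta<g .
\end{equation}
We say that an array is \emph{balanced} if the integers $|Z_{ij}|-\dim V_{ij}$ are all non-negative or all
non-positive. It suffices to find a balanced array for which every $\mathrm{ev}_{ij}$ has maximal rank. Two cases will
be treated separately:
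\begin{itemize}
\item[(a)] $g-1<\alpha<g$ and $1<\beta<2$;
\item[(b)] $g=5$ and $2<\beta\leq\alpha<3$.
\end{itemize}

Assume first that we are in neither of them, and take $B=\Pp^1$, so that $h=g$. Then
\begin{equation}\label{eq:room}
\ce\alpha+\ce\beta-1\leq g .
\end{equation}
Indeed, if $\fl\beta\geq2$, the left hand side is at most $\fl\alpha+\fl\beta+1\leq\fl\alpha\fl\beta+1\leq g$. If
$\fl\beta=1$, then $\alpha<g$ by \eqref{eq:range}, hence $\alpha\leq g-1$ because (a) is excluded.

Put $u_i=\beta x_i\in[0,\beta)$. By \eqref{eq:room}, there is room for an array with the following columns:
\begin{itemize}
\item for $c=0,\dots,\ce\beta-1$, a column \emph{of the first kind}, with
\[
\theta_i=\min\{1,\max\{0,u_i-c\}\},\qquad\theta'_i=\theta_{i-1};
\]
\item for $c=1,\dots,\ce\alpha-1$, a column \emph{of the second kind}, with $\theta_i=\theta_i'=\{u_i-c\beta\}$ if
$c<\alpha_i$, and $\theta_i=\theta_i'=0$ otherwise;
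\item zero columns in the remaining places.
\end{itemize}
Let $D_{ij}$ and $D'_{ij}$ be the contributions to the sum in \eqref{eq:count} of the columns of the first and of the
second kind, respectively.

\begin{claim}\label{cl:first}
One has $D_{ij}+D'_{ij}=\alpha_i\beta_j-\kappa_{ij}$, where $\kappa_{ij}\in\{\fl{\alpha\beta},\ce{\alpha\beta}\}$. In
particular, the array is balanced.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:first}]
In the $c$-th column of the first kind, $\fl{\theta_i+y_j}$ equals $1$ if $u_i+y_j\geq c+1$, and $0$ otherwise. These numbers add up to
$\fl{u_i+y_j}$. Also, $\delta_j(\theta,\theta)$ depends only on $\{\theta\}$. Hence
\[
D_{ij}=\delta_j(u_i,u_{i-1}),\qquad D'_{ij}=\sum_{c=1}^{\alpha_i-1}\delta_j(u_i-c\beta,\,u_i-c\beta).
\]
By \eqref{eq:xy} we have $u_i-\alpha_i\beta=u_{i-1}-\alpha\beta$. Add the identities \eqref{eq:key} for
$\theta=u_i-c\beta$, $0\leq c<\alpha_i$, and regroup the terms. This gives
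\[
\alpha_i\beta_j=\delta_j(u_i,\,u_{i-1}-\alpha\beta)+D'_{ij}=D_{ij}+D'_{ij}+\kappa_{ij},
\]
where $\kappa_{ij}=\fl{u_{i-1}+y_{j-1}}-\fl{u_{i-1}+y_{j-1}-\alpha\beta}$ is either $\fl{\alpha\beta}$ or
$\ce{\alpha\beta}$. By \eqref{eq:dimV} and \eqref{eq:count}, $|Z_{ij}|-\dim V_{ij}=g-\kappa_{ij}$. This is
non-negative if $\alpha\beta\leq g$, and non-positive if $\alpha\beta\geq g$.
\end{proof}

\begin{claim}\label{cl:square}
For this array, every $\mathrm{ev}_{ij}$ has maximal rank.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:square}]
By Lemma \ref{lem:rat}(i) we may assume $\alpha_i=\beta_j=:a$, and the case $a=1$ is trivial. Let $a\geq2$. By the description
just given, the non-zero contributions of the columns of the first kind all have the same sign. There are at most $a-1$ non-zero
contributions of the second kind, and they all have the sign of $y_j-y_{j-1}=a-\beta$. We distinguish three cases.

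If $D_{ij}\leq0$, then $\nu(Z_{ij})\leq a-1\leq\binom a2$, and Lemma \ref{lem:rat}(ii) applies.

If $D_{ij}>0$ and $D'_{ij}<0$, then $a<\beta\leq\alpha$, so $\kappa_{ij}\geq a^2$. By Claim \ref{cl:first},
$\nu(Z_{ij})=D_{ij}\leq-D'_{ij}\leq a-1$, and Lemma \ref{lem:rat}(ii) applies again.

If $D_{ij}>0$ and $D'_{ij}\geq0$, no contribution is negative, so $\lambda(Z_{ij})=g$. By Lemma \ref{lem:rat}(iii), it
suffices to check that $g\geq\binom{a+1}2$. For $a=2$ this is the hypothesis $g\geq3$. By \eqref{eq:range} we have
$g\geq(a-1)^2+1$, which is enough for $a\geq4$. For $a=3$ the inequality can fail only if $g=5$. Then
$\fl\alpha=\fl\beta=2$ and $\ce\alpha=\ce\beta=3$, which is the excluded case (b).
\end{proof}

It remains to deal with cases (a) and (b), which require arrays with fewer non-zero columns. Let $\gamma=g/\alpha$, so that
$m\gamma=rg$. For $c\in\ZZ/m$ define the \emph{weight}
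\[
\gamma_c=\fl{c\gamma}-\fl{(c-1)\gamma}\in\{\fl\gamma,\ce\gamma\}.
\]
The weights add up to $rg$. In the next claim $B$ is either rational or elliptic.

\begin{claim}\label{cl:second}
Let $\ZZ/m=\bigsqcup_iI_i$ be a partition with $|I_i|=\alpha_i$, and let $d_i=\sum_{c\in I_i}\gamma_c-g$. Assume
$\alpha_i+|d_i|\leq h$ for all $i$. Then there is a balanced array with the following property: if $\alpha_i+|d_i|<h$, then
$\theta_{ik}=\theta'_{ik}=0$ for some $k$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:second}]
Let $\xi_c=\{c\gamma\}$, so that $\xi_{c-1}=\xi_c-\gamma+\gamma_c$. To each $i$ attach a list of $h$ ordered pairs, as follows.
Take the pairs $(\xi_c,\xi_{c-1})$ for $c\in I_i$. Add $|d_i|$ copies of $(1,0)$ if $d_i>0$, or of $(0,1)$ if $d_i<0$.
Complete the list with copies of $(0,0)$, which we call \emph{idle}. The sum of $\delta_j$ over the $i$-th list is
\begin{equation}\label{eq:list}
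\sum_{c\in I_i}\big(\delta_j(\xi_c,\xi_c-\gamma)-\gamma_c\big)+d_i=\sum_{c\in I_i}\delta_j(\xi_c,\xi_c-\gamma)-g .
\end{equation}

Since $\sum d_i=0$, the $rh$ first entries of all the lists form the same multiset as the $rh$ second entries. Match each first
entry with a second entry of the same value, bijectively, in such a way that the two entries of each idle pair are matched with
each other. This defines an $h$-regular bipartite multigraph on two copies of $\ZZ/r$, with edges labelled by the common values. By
K\"onig's theorem \cite{Ko}, the edges of an $h$-regular bipartite multigraph can be partitioned into $h$ perfect matchings. Let $\theta_{ik}$
(resp.\ $\theta'_{ik}$) be the label of the edge of the $k$-th matching at the vertex $i$ of the first (resp.\ second) copy.
This is an array, and the idle pairs give the stated property.

The sum of $\delta_j$ over a list does not change if its first entries and its second entries are permuted independently. Hence, by
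\eqref{eq:dimV}, \eqref{eq:count} and \eqref{eq:list},
\[
|Z_{ij}|-\dim V_{ij}=\sum_{c\in I_i}\big(\delta_j(\xi_c,\xi_c-\gamma)-\beta_j\big).
\]
By \eqref{eq:key}, every summand is non-negative if $\gamma\geq\beta$, and non-positive if $\gamma\leq\beta$.
\end{proof}

In case (a), take $B=\Pp^1$, so that $h=g$. We have $1<\gamma<2$, and exactly $rg-m$ weights are equal to $2$. This is also
the number of indices $i$ with $\alpha_i=g-1$, the others having $\alpha_i=g$. Put one element of weight $2$ in each $I_i$ with
$\alpha_i=g-1$. Then all the $d_i$ vanish, and Claim \ref{cl:second} gives a balanced array. Since $\beta_j\leq2$, Lemma
\ref{lem:rat}(i) applies to $\mathrm{ev}_{ij}$ unless $g=3$ and $\alpha_i=\beta_j=2$. In that event $\alpha_i<h$, so
$\theta_{ik}=\theta'_{ik}=0$ for one of the three indices $k$. Hence $\nu(Z_{ij})\leq1$ or $\lambda(Z_{ij})=3$, and
Lemma \ref{lem:rat}(ii) or (iii) applies.

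In case (b), take $B$ elliptic, so that $h=4$. Let $n$ be the number of indices $i$ with $\alpha_i=3$. The other $r-n$ have
$\alpha_i=2$, and $m=2r+n$. If $\alpha\leq5/2$, the weights are $2$ or $3$, and $5r-2m=r-2n$ of them are equal to $3$. We put
the latter in distinct sets $I_i$ with $\alpha_i=2$. If $\alpha>5/2$, the weights are $2$ or $1$, and $2m-5r=2n-r$ of them are equal
to $1$. We put the latter in distinct sets $I_i$ with $\alpha_i=3$. Either way $|d_i|\leq1$ for all $i$, so Claim
\ref{cl:second} gives a balanced array. By Lemma \ref{lem:ell}, every $\mathrm{ev}_{ij}$ has maximal rank.
\end{proof}

\section{Some applications}\label{S:App}

In this section, unless otherwise stated, $C$ is a general curve of genus $g\geq3$.

\subsection{Theta divisors of kernel bundles}

A vector bundle $M$ on $C$ is said to have a \emph{theta divisor in rank $s$} if
$h^0(M\otimes\Ff)=h^1(M\otimes\Ff)=0$ for some vector bundle $\Ff$ of rank $s$. By Riemann--Roch, this requires
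$s\mu(M)\in\ZZ$.

\begin{corollary}\label{cor:theta}
Let $\Ef$ be a general stable bundle of rank $r$ and degree $d>rg$. Then $M_\Ef$ has a theta divisor in rank $s$ for every $s\geq1$
such that $s\mu(M_\Ef)\in\ZZ$. In particular, $M_\Ef$ is semistable.
\end{corollary}

\begin{proof}
The bundle $M_\Ef$ is defined by Lemma \ref{lem:gg}, and its slope is $-1-g/\alpha$. By taking direct sums, we reduce to the
smallest $s$ with $sg/\alpha\in\ZZ$. Let $\Ff$ be general of rank $s$, with $\beta=g/\alpha$. Then $\Ff$ is non-special and, by
Theorem \ref{thm:main}, $\tau_{\Ef,\Ff}$ is an isomorphism. So $M_\Ef\otimes\Ff$ has no cohomology. A subbundle
$M'\subset M_\Ef$ with $\mu(M')>\mu(M_\Ef)$ would have $\chi(M'\otimes\Ff)>0$, which is impossible.
\end{proof}

\begin{remark}
The assumption $g\geq3$ is needed. If $g=2$ and $3<\mu(\Ef)<4$, then $\mu(M_\Ef)<-2$, and the sequence \eqref{eq:g2}
destabilizes $M_\Ef$.
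\end{remark}

\subsection{Fibre products of scrolls}

Let $(\Ef,\Ff)$ be general, with $\alpha,\beta>0$. The tautological linear systems of the two scrolls define a morphism
\[
\Pp(\Ef)\times_C\Pp(\Ff)\longrightarrow\Pp^{r(\alpha+1)-1}\times\Pp^{s(\beta+1)-1},
\]
and $\tau_{\Ef,\Ff}$ is the pull-back map on forms of bidegree $(1,1)$. Theorem \ref{thm:main} and \eqref{eq:index} give:

\begin{corollary}
The bilinear forms vanishing on the image of $\Pp(\Ef)\times_C\Pp(\Ff)$ form a vector space of dimension
$rs\cdot\max\{0,\alpha\beta-g\}$.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{Ba} E.~Ballico, \emph{Multiplication of sections of stable vector bundles: the injectivity range},
Rend. Sem. Mat. Univ. Pol. Torino \textbf{59} (2001), no.~3.

\bibitem{BE} E.~Ballico, Ph.~Ellia, \emph{The maximal rank conjecture for nonspecial curves in $\Pp^n$},
Math. Z. \textbf{196} (1987), 355--367.

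\bibitem{BDG} I.~Burban, Yu.~Drozd, G.-M.~Greuel, \emph{Vector bundles on singular projective curves}, in:
Applications of algebraic geometry to coding theory, physics and computation, Kluwer, 2001, 1--15.

\bibitem{Bu1} D.~C.~Butler, \emph{Normal generation of vector bundles over a curve},
J. Differential Geom. \textbf{39} (1994), 1--34.

\bibitem{Bu2} D.~C.~Butler, \emph{Birational maps of moduli of Brill--Noether pairs}, arXiv:alg-geom/9705009.

\bibitem{CCFM} A.~Calabri, C.~Ciliberto, F.~Flamini, R.~Miranda, \emph{Non-special scrolls with general moduli},
Rend. Circ. Mat. Palermo \textbf{57} (2008), 1--31.

\bibitem{FL} G.~Farkas, E.~Larson, \emph{The minimal resolution property for points on general curves},
Ann. Sci. \'Ec. Norm. Sup\'er. (2025).

\bibitem{FNO} S.~Feyzbakhsh, A.~Novik, A.~Ortega, \emph{Butler's conjecture for K3 curves}, arXiv:2611.08333.

\bibitem{GT} T.~Gwena, M.~Teixidor i Bigas, \emph{Maps between moduli spaces of vector bundles and the base locus
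of the theta divisor}, arXiv:0706.3953.

\bibitem{Hi2} A.~Hirschowitz, \emph{La m\'ethode d'Horace pour l'interpolation \`a plusieurs variables},
Manuscripta Math. \textbf{50} (1985), 337--388.

\bibitem{Hi} A.~Hirschowitz, \emph{Probl\`emes de Brill--Noether en rang sup\'erieur}, preprint, Universit\'e de Nice, 1986.

\bibitem{Ho} N.~Hoffmann, \emph{Moduli stacks of vector bundles on curves and the King--Schofield rationality proof}, in:
Cohomological and geometric approaches to rationality problems, Progr. Math. \textbf{282}, Birkh\"auser, 2010, 133--148.

\bibitem{Ko} D.~K\"onig, \emph{\"Uber Graphen und ihre Anwendung auf Determinantentheorie und Mengenlehre},
Math. Ann. \textbf{77} (1916), 453--465.

\bibitem{La} E.~Larson, \emph{The maximal rank conjecture}, arXiv:1711.04906.

\bibitem{Mu} D.~Mumford, \emph{Varieties defined by quadratic equations}, in: Questions on algebraic varieties
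(C.I.M.E., Varenna, 1969), Cremonese, 1970, 29--100.

\bibitem{Re} R.~Re, \emph{Multiplication of sections and Clifford bounds for stable vector bundles on curves},
Comm. Algebra \textbf{26} (1998), 1931--1944.

\bibitem{RT} B.~Russo, M.~Teixidor i Bigas, \emph{On a conjecture of Lange},
J. Algebraic Geom. \textbf{8} (1999), 483--496.

\end{thebibliography}

\end{document}
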